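\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\td}{\theta^\delta}
\newcommand{\step}[1]{\smallskip\noindent\underline{\bf #1}:}

\title{\bf Nonlocal transport equations with\\ large and non-monotone data:\\
H\"older bounds and global continuous solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the equation $\partial_t\theta+u\,\partial_x\theta=0$ with $u=\Lambda^\sigma H\theta$ and $-1<\sigma<1$. For $\sigma=0$ it is the model of C\'ordoba, C\'ordoba and Fontelos. Its smooth solutions blow up, and for $\sigma\ge0$ the existence of global weak solutions for general data has been an open problem. We attach to each particle a gradient entropy, built on the superlevel sets that contain the particle, and we show that it decreases. This gives a global continuous solution for all data with derivative in $L\log L$ that are periodic, or non-negative and integrable. No smallness, symmetry or monotonicity is assumed. For almost every time the solution is H\"older continuous of every order below $(1+\sigma)/3$. Along each characteristic of a classical solution we obtain a one-sided, time-integrated bound of every order below $(1+\sigma)/2$, the exponent conjectured by Silvestre and Vicol.
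\end{abstract}

\noindent{\small{\bf AMS Classification:} 35Q35, 35D30, 35B65, 35R11.}\\
{\small{\bf Key words:} Nonlocal transport, Hilbert transform, gradient entropy, weak solutions, continuation after blow-up, H\"older regularity.}

\section{Introduction and main result}

\subsection{Setting of the problem}

The subject of this paper is the Cauchy problem
\begin{equation}\label{eq}
\partial_t\theta+u\,\partial_x\theta=0,\qquad u=\Lambda^\sigma H\theta\quad\mbox{on }(0,\infty)\times\Omega,\qquad \theta(0,\cdot)=\theta_0 .
\end{equation}
Here $-1<\sigma<1$, $\Lambda=(-\partial_{xx})^{1/2}$, and $H$ is the Hilbert transform with the convention $\partial_xH=-\Lambda$. The domain $\Omega$ is $\R$ or $\T=\R/\mathbb Z$. Functions on $\T$ are viewed as periodic functions on $\R$, and $\|\cdot\|_p$ is the norm of $L^p(\Omega)$.

The case $\sigma=0$ is the model of C\'ordoba, C\'ordoba and Fontelos \cite{CCF}, a one-dimensional analogue of the surface quasi-geostrophic and Birkhoff--Rott equations. The whole family is studied in \cite{DL,SV}; its endpoint $\sigma=1$ is a Hamilton--Jacobi equation. Smooth solutions blow up in finite time, and we ask whether \eqref{eq} can be solved after that time.

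Let $m_0(z)=c_\sigma|z|^{-2-\sigma}$ be the kernel of $\Lambda^{1+\sigma}$. For $z>0$ we set
$$\Delta_zf=f(\cdot+z)-f,\qquad W_zf(x)=\int_0^z\big(f(x+y)-f(x-y)\big)\,dy .$$
The velocity is then $u=\int_0^\infty m_0(z)W_z\theta\,dz$, and $\partial_xu=-\Lambda^{1+\sigma}\theta$. Since
\begin{equation}\label{W}
\|W_zf\|_\infty\le2\|f\|_1,\qquad \|W_zf\|_1\le z^2\|f'\|_1,
\end{equation}
we have $u\in L^1+L^\infty$ as soon as $\theta\in W^{1,1}(\Omega)$. We make two assumptions on the initial data:
$$(H1)\qquad \theta_0\in W^{1,1}(\Omega)\quad\mbox{and}\quad
E_0:=\int_\Omega\Big(|\theta_0|+|\theta_0'|\ln(e+|\theta_0'|)\Big)dx<\infty,$$
$$(H2)\qquad \inf_\Omega\theta_0=0 .$$
On $\T$, assumption $(H2)$ is only a normalization, because a constant may be added to $\theta$. On $\R$ it means $\theta_0\ge0$. We put $M=\|\theta_0\|_\infty\le E_0$ and discard the trivial case $M=0$.

A \emph{weak solution} is a function $\theta\in L^\infty(0,\infty;W^{1,1})\cap L^2(0,\infty;\dot H^{(1+\sigma)/2})$ such that, for all $\varphi\in C^\infty_c([0,\infty)\times\Omega)$,
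\begin{equation}\label{weak}
\int_0^\infty\!\!\int_\Omega\Big(\theta\,\partial_t\varphi+u\,\theta\,\partial_x\varphi-\Lambda^{\frac{1+\sigma}2}\theta\;\Lambda^{\frac{1+\sigma}2}(\varphi\theta)\Big)+\int_\Omega\theta_0\,\varphi(0,\cdot)=0 .
\end{equation}
A \emph{classical solution} on $[0,T^*)$ is a $C^1$ solution that belongs to $C([0,T^*);L^1\cap C^{1,\beta}_b)$ for some $\beta>\max(\sigma,0)$.

\subsection{Main result}

For $0<\mu\le1$, a continuous function $f$ and $x\in\R$, we define
\begin{equation}\label{defv}
v_{f,x}(y)=\Big(f(x)-\min_{[x,y]}f\Big)^{1+\mu},\qquad
\omega_\mu(r)=\Big(\ln\big(e+\tfrac1r\big)\Big)^{-\frac1{1+\mu}},
\end{equation}
where $[x,y]$ is the segment with endpoints $x$ and $y$. We write $[f]_\alpha$ for the H\"older seminorm of order $\alpha$.

\begin{theo}[\bf Global existence of a continuous solution]\label{th1}
Let $-1<\sigma<1$ and assume $(H1)$ and $(H2)$. There is a function $\theta\in C([0,\infty)\times\Omega)$ with the following properties, in which $\mu\in(0,1]$ is arbitrary and $C=C(\sigma,\mu,E_0)$.

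\smallskip\noindent i) {\bf Existence of a weak solution.} The function $\theta$ is a weak solution of \eqref{eq}. For every $t\ge0$ we have $\theta(t)\in W^{1,1}(\Omega)$, $0\le\theta(t)\le M$, $\|\partial_x\theta(t)\|_1\le\|\theta_0'\|_1$, the mass balance
\begin{equation}\label{mass}
\|\theta(t)\|_1+\int_0^t\|\Lambda^{\frac{1+\sigma}2}\theta\|_2^2=\|\theta_0\|_1,
\end{equation}
and the gradient entropy estimate
\begin{equation}\label{ent}
\int_\R|v'_{\theta(t),x}|\,\ln\big(e+|v'_{\theta(t),x}|\big)\,dy\le C\qquad\mbox{for every }x .
\end{equation}

\noindent ii) {\bf Continuity.} For all $t,t'\ge0$ and all $x,x'$,
\begin{equation}\label{mod}
|\theta(t,x)-\theta(t',x')|\le C\,\omega_\mu\big(|t-t'|+|x-x'|\big).
\end{equation}

\noindent iii) {\bf H\"older regularity for almost every time.} We have
\begin{equation}\label{hol}
\int_0^\infty[\theta(t)]_\alpha^{3+\mu}\,dt\le C\qquad\mbox{with }\alpha=\frac{1+\sigma}{3+\mu}.
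\end{equation}
If $\sigma<1/2$, then $u(t)$ is continuous for a.e.\ $t$, $\partial_t\theta\in L^3_{loc}([0,\infty);L^1(\Omega))$, and \eqref{eq} holds almost everywhere.
\end{theo}

The proof develops an idea of El Hajj and Monneau \cite{EM}. For diagonal hyperbolic systems with non-decreasing data, they controlled the entropy $\int w\ln w$ of the gradient $w$, and obtained continuous solutions from the resulting $L\log L$ bound. A related estimate is due to Cannone, El Hajj, Monneau and Ribaud \cite{CEMR}. In these works the gradient has a sign. For \eqref{eq} the blow-up in \cite{CCF} occurs at a maximum, where the sign changes. Our new ingredient is the entropy \eqref{S}, which decreases whatever the shape of the solution.

\begin{rem}[\bf Limits of the result]
Our approximation is not a viscous one. We do not prove that the solution is unique or that it is a vanishing viscosity limit, and we do not treat the equation with fractional dissipation.
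\end{rem}

\noindent{\bf Open question:} Do the vanishing viscosity limits of \eqref{eq} satisfy \eqref{mod} and \eqref{hol}?

\subsection{Application to classical solutions}

\begin{theo}[\bf Bounds up to blow-up, and continuation]\label{th2}
Assume $(H1)$ and $(H2)$, and let $\theta$ be a classical solution on $[0,T^*)$.

\smallskip\noindent i) For every $\mu\in(0,1]$ and every characteristic $\dot X=u(t,X)$,
\begin{equation}\label{traj}
\int_0^{T^*}\sup_{y\ne X(t)}\frac{\big(\theta(t,X(t))-\theta(t,y)\big)_+^{2+\mu}}{|X(t)-y|^{1+\sigma}}\,dt\le C(\sigma,\mu,E_0).
\end{equation}

\noindent ii) The solution of Theorem \ref{th1} can be chosen equal to $\theta$ on $[0,T^*)$. In particular $\theta$ satisfies \eqref{ent}, \eqref{mod} and \eqref{hol} on $[0,T^*)$.
\end{theo}

\begin{rem}[\bf The first singularity]
Follow a maximum point in \eqref{traj}. The component of $\{\theta(t)>M/2\}$ around it has length at most $2\|\theta_0\|_1/M$, so the integrand is bounded from below. This recovers the known fact that $T^*<\infty$. By \eqref{mod}, $\theta(t)$ converges uniformly as $t\uparrow T^*$ to a continuous function. Hence the singularity is never a jump, nor a needle of positive height and zero width.
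\end{rem}

\subsection{A brief review of some related literature}

Blow-up for $\sigma=0$ was proved in \cite{CCF,CCF2}. Other proofs are due to Kiselev \cite{K}, Silvestre and Vicol \cite{SV}, and Li and Rodrigo \cite{LR}. For $\sigma\ne0$ see Dong and Li \cite{DL} and \cite{SV}, and for a recent account see Zhang \cite{Z}. Hoang and Radosz \cite{HR} point out that the blow-up proofs do not control the shape of the solution at the singular time. For a modified equation they show that either a cusp or a needle forms. Theorem \ref{th2} excludes the needle for \eqref{eq} itself.

After blow-up, explicit solutions are known for $\sigma=0$: the expanding semicircle of Castro and C\'ordoba \cite{CC}, and the cusp $-|x|^{1/2}-ct$, see \cite{SV}. For general data and $\sigma\ge0$ the difficulty is compactness. The identity \eqref{mass} bounds approximate solutions in $L^2_t\dot H^{(1+\sigma)/2}$, whereas \eqref{weak} requires strong convergence in that same space. (For $\sigma<0$ the $BV$ bound suffices to pass to the limit, but it does not give continuity.) Lazar \cite{La} describes this obstruction as an open problem even with critical or supercritical dissipation. Bae, Granero-Belinch\'on and Lazar \cite{BGL1} construct weak solutions for dissipative variants.

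The closest result for \eqref{eq} is in \cite{BGL2}. For $\sigma=0$ and non-negative data in $L^1\cap L^\infty(\R)$, the same authors obtain a global \emph{weak super-solution}, for which \eqref{weak} is replaced by an inequality. Their class of data is larger than ours. On our class, which contains all smooth periodic data and all non-negative Schwartz data, Theorem \ref{th1} gives the equality.

Silvestre and Vicol \cite{SV} conjectured that vanishing viscosity limits are bounded in $C^{(1+\sigma)/2}$ at positive times. They proved such a bound for stationary solutions with bounded forcing that are even and monotone on each half-line. The exponent $(1+\sigma)/(2+\mu)$ in \eqref{traj} tends to theirs as $\mu\to0$. Our bound is one-sided and integrated in time, so it does not prove the conjecture. To our knowledge, however, \eqref{mod}, \eqref{hol} and \eqref{traj} are the first a priori continuity estimates for \eqref{eq} that hold for general data.

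\subsection{Organization of the paper}

Section \ref{s2} constructs the approximate solutions. Section \ref{s3} proves the entropy inequality and derives uniform bounds from it. Section \ref{s4} takes the limit and proves both theorems.

\section{Global existence for an approximated problem}\label{s2}

Viscosity would allow two components of a superlevel set to merge, and our entropy could then increase. We use instead two operations, one that moves the components and one that deletes some of them.

For $0<\delta\le1$ let $m_\delta(z)=c_\sigma(|z|+\delta)^{-2-\sigma}$. This kernel is integrable, and it is convex on each half-line. We set
$$\cL_\delta f(x)=\int_\R m_\delta(x-y)\big(f(x)-f(y)\big)dy,\qquad U_\delta f=\int_0^\infty m_\delta(z)W_zf\,dz,$$
so that $\partial_xU_\delta f=-\cL_\delta f$. We also write $\cL_0=\Lambda^{1+\sigma}$. For $f\in W^{1,1}$ and $\varphi\in C^1_c(\Omega)$, an integration by parts gives
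\begin{equation}\label{nz}
n_z(f,\varphi):=-\int_\Omega\varphi f'\,W_zf=\int_\Omega\Big(\varphi'f\,W_zf-\Delta_zf\,\Delta_z(\varphi f)\Big).
\end{equation}
Let $\cN_\delta(f,\varphi)=\int_0^\infty m_\delta(z)\,n_z(f,\varphi)\,dz$. For $\delta>0$ this is $-\int\varphi f'U_\delta f$. For $\delta=0$ it is the sum of the two nonlinear terms in \eqref{weak}.

We work in the class
$$\cC=\big\{f\in W^{1,1}(\Omega):\ \inf f=0,\ \|f\|_\infty\le M,\ \|f\|_1\le\|\theta_0\|_1,\ \|f'\|_1\le\|\theta_0'\|_1\big\}.$$
If $f\in\cC$ and $s>0$, each component of $\{f>s\}\subset\R$ is an open interval of length at most $\|\theta_0\|_1/s$, and $f=s$ at its endpoints. In the periodic case this is so because $f$ vanishes in every period.

\begin{lem}[\bf Regularized transport]\label{ltr}
Let $\delta>0$ and $f\in\cC$. The equation $\partial_t\theta+u\,\partial_x\theta=0$, $u=U_\delta\theta$, has a global solution $\theta(t)=f\circ X(t,\cdot)^{-1}\in\cC$, where $X$ is the flow of $u$. This flow is $C^1$, and $|\partial_xu|\le\ell_\delta:=M\|m_\delta\|_{L^1(\R)}$.
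\end{lem}

\begin{proof}
Let $\mathcal V$ be the set of $v\in C([0,\tau];C_b(\Omega))$ that are $\ell_\delta$-Lipschitz in $x$, with the uniform norm. Let $X_v$ be the flow of $v$, and $\theta_v=f\circ X_v^{-1}$. Differentiating in $\lambda$ along the maps $(1-\lambda)X_v+\lambda X_w$, we get
$$\|\theta_v(t)-\theta_w(t)\|_1\le\|f'\|_1\|X_v(t)-X_w(t)\|_\infty\le\|f'\|_1\,\tau e^{\ell_\delta\tau}\|v-w\|_\infty .$$
In the same way $\theta_v$ is continuous in time with values in $L^1$. Moreover $U_\delta$ is bounded from $L^1$ to $L^\infty$ by \eqref{W}, and $|\cL_\delta\theta_v|\le\ell_\delta$. So $v\mapsto U_\delta\theta_v$ is a contraction of $\mathcal V$ for some $\tau=\tau(\delta,\sigma,E_0)$.

At the fixed point $\partial_xu=-\cL_\delta\theta$ is continuous, so the flow is $C^1$. The range and the total variation of $\theta$ are preserved, and $\frac d{dt}\int\theta=-\int\theta\,\cL_\delta\theta\le0$. Hence $\theta(t)\in\cC$ and the construction can be repeated.
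\end{proof}

The second operation is the \emph{opening} of mathematical morphology \cite{Se}:
$$O_\delta f(x)=\max\Big\{\min_Jf:\ J\mbox{ a closed interval of length }\delta,\ x\in J\Big\}.$$

\begin{lem}[\bf Removal of thin components]\label{lop}
Let $f\in\cC$ and $g=O_\delta f$. For every $s$, the set $\{g>s\}$ is the union of the components of $\{f>s\}$ of length greater than $\delta$. Moreover $g\in\cC$, $g\le f$, and
$$g'=f'\,\one_{\{g=f\}},\qquad \|f-g\|_1\le\delta\big(\|f'\|_1-\|g'\|_1\big).$$
\end{lem}

\begin{proof}
The first statement, the continuity of $g$ and the bounds $0\le g\le f$ follow from the definition. Suppose that $s:=g(x)<f(x)$, and let $J$ be the component of $\{f>s\}$ containing $x$. Then $|J|\le\delta$ and $g\le s$ on $J$. For $s'<s$, the set $\{g>s'\}$ contains the component of $\{f>s'\}$ through $x$, hence contains $J$. Thus $g=s$ on $J$, while $f=s$ on $\partial J$.

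So $g$ is obtained by replacing $f$ with its endpoint value on disjoint intervals $J$ of length at most $\delta$. This gives the formula for $g'$, and $\int_J(f-g)\le\delta\int_J|f'|$.
\end{proof}

We now define $\td$, starting the approximation at a time $t_0\ge0$. For Theorem \ref{th1} alone one takes $t_0=0$. If a classical solution is given on $[0,T^*)$, we allow any $t_0<T^*$ and let $\td$ be that solution on $[0,t_0)$. It lies in $\cC$, by the last lines of the proof of Lemma \ref{ltr}. We put
$$\delta(t)=0\ \mbox{ for }t<t_0,\qquad\delta(t)=\delta\ \mbox{ for }t\ge t_0,\qquad t_i=t_0+i\,\frac{\ln2}{\ell_\delta}.$$
At each time $t_i$, $i\ge0$, we set $\td(t_i)=O_\delta\td(t_i^-)$, with $\td(0^-)=\theta_0$. On $[t_i,t_{i+1})$ we use Lemma \ref{ltr}. Let $u^\delta$ be the velocity, so that $\partial_xu^\delta=-\cL_{\delta(t)}\td$, and let $X(t,\xi)$ be its flow on $[0,\infty)$.

\begin{pro}[\bf Properties of the approximate solution]\label{pap}
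We have $\td(t)\in\cC$ for all $t$, and the following holds.

\smallskip\noindent i) Every component of a superlevel set of $\td(t)$ has length at least $\delta(t)/2$.

\smallskip\noindent ii) The function $g(t,\xi)=\td(t,X(t,\xi))$ is non-increasing in $t$, and $\partial_\xi g=\theta_0'\one_{\{g=\theta_0\}}$. If $0<\lambda<g(T,\xi)$ and $t\le T$, the component of $\{\td(t)>\lambda\}$ containing $X(t,\xi)$ is the image under $X(t,\cdot)$ of the component of $\{\theta_0>\lambda\}$ containing $\xi$.

\smallskip\noindent iii) We have $\|\td(0)-\theta_0\|_1\le\delta E_0$. For $\varphi\in C^\infty_c([0,\infty)\times\Omega)$ and $0\le t'\le t''$,
$$\left|\Big[\int_\Omega\td\varphi\Big]_{t'}^{t''}-\int_{t'}^{t''}\Big(\int_\Omega\td\partial_t\varphi+\cN_{\delta(t)}(\td,\varphi)\Big)dt\right|\le\delta E_0\|\varphi\|_\infty .$$
\end{pro}

\begin{proof}
At time $t_i$ all lengths exceed $\delta$. The bound $|\partial_xu^\delta|\le\ell_\delta$ lets them shrink by at most one half before $t_{i+1}$. This is i). For ii), note that $g$ changes only at the times $t_i$. There each component is either kept whole or deleted, and the formula for $\partial_\xi g$ follows by induction from Lemma \ref{lop}. In iii), the only error comes from the jumps at the times $t_i$. Their $L^1$ norms add up to at most $\delta\|\theta_0'\|_1$, because the bound in Lemma \ref{lop} telescopes.
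\end{proof}

\section{$\delta$-uniform {\it a priori} estimates}\label{s3}

We first explain the idea formally. The gradient $w=\partial_x\theta$ solves $\partial_tw+\partial_x(uw)=0$. If $w\ge0$, then
$$\frac d{dt}\int w\ln w=-\int w\,\partial_xu=-\int w\,\Lambda^\sigma Hw=0,$$
since $\Lambda^\sigma H$ is skew-adjoint. This is the computation of \cite{EM}, with a quadratic form that vanishes identically. If $w$ changes sign, the derivative of $\int|w|\ln|w|$ is $\int|w|\,\Lambda^{1+\sigma}\theta$. It has no sign, and for $\sigma=0$ it diverges at the cusp $-|x|^{1/2}$.

We make three changes. We keep only the superlevel intervals that contain a given particle; the rest of the solution then contributes with a favourable sign. We add a multiple of the logarithm of their length, which compensates the interaction between their two sides. Finally, we weight each level by its depth below the particle, which creates dissipation.

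From now on $\mu\in(0,1]$ is fixed, and $C$ denotes constants depending only on $\sigma,\mu,E_0$. In particular they do not depend on $\delta$ or $t_0$. We write $\ln_\pm=\max(\pm\ln,0)$.

Let $f\in\cC$ and $0<s<f(x)$. For $0<h<s$, let
$$I(h)=(a(h),b(h))\mbox{ be the component of }\{f>s-h\}\mbox{ containing }x,\qquad L(h)=b(h)-a(h).$$
These intervals increase with $h$, and $\inf L>0$. For a.e.\ $h$ the monotone function $a$ is differentiable at $h$. Also $f$ is differentiable at $a(h)$ for a.e.\ $h$, since $f$ maps null sets to null sets. Differentiating $f(a(h))=s-h$, and arguing likewise for $b$, we find
\begin{equation}\label{inv}
|f'(a(h))|\,|a'(h)|=|f'(b(h))|\,|b'(h)|=1\qquad\mbox{for a.e. }h .
\end{equation}
With a number $\kappa=\kappa(\sigma,\mu)\in(0,1)$ chosen in \eqref{kappa} below, we define the \emph{gradient entropy}
\begin{equation}\label{S}
S[f;x,s]=\int_0^sh^\mu\Big(\ln|f'(a(h))|+\ln|f'(b(h))|+2\kappa\ln L(h)\Big)dh .
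\end{equation}

\begin{pro}[\bf Gradient entropy inequality]\label{pent}
There is $\nu=\nu(\sigma,\mu)>0$ such that, whenever $0<s<\td(T,X(T,\xi))$,
$$S[\td(T);X(T,\xi),s]+\nu\int_0^T\sup_y\frac{(s-\td(t,y))_+^{2+\mu}}{(|X(t,\xi)-y|+\delta(t))^{1+\sigma}}\,dt\le S[\theta_0;\xi,s].$$
\end{pro}

The proof uses three lemmas. The first shows that $S$ is well defined and coercive, and it is here that $\kappa<1$ is needed.

\begin{lem}[\bf $L\log L$ estimate]\label{lco}
Let $f\in\cC$ and $0<s<f(x)$. The negative part of the integrand in \eqref{S} is integrable, and
\begin{equation}\label{coer}
\frac{1-\kappa}2\int_0^sh^\mu\Big(\ln_+|f'(a)|+\ln_+|f'(b)|\Big)dh\le S[f;x,s]+C .
\end{equation}
Moreover $S[\theta_0;\xi,s]\le C$ whenever $0<s<\theta_0(\xi)$.
\end{lem}

\begin{proof}
Since $L(h)\le\|\theta_0\|_1/(s-h)$, we have $\int_0^sh^\mu\ln_+L\le C$. The area formula bounds both $\int_0^s\ln_+|f'(a)|\,dh$ and $\int_0^s\ln_+|f'(b)|\,dh$ by $\int_\Omega|f'|\ln_+|f'|$. This proves the last statement.

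Let $V=\int_0^sh^\mu\ln_-L\,dh$, which is finite. Put $\zeta(h)=h(1-h/s)$ and $\eta=(1-\kappa)/4$. By \eqref{inv} we have $1/|f'(a)|\le L'$ a.e., so
$$\ln_-\big(L|f'(a)|\big)\le\ln_+\frac{L'}L\le\eta\,\zeta\,\frac{L'}L+\ln_+\frac1{\eta\zeta}.$$
The function $\ln L$ is non-decreasing, $\zeta\ln L$ vanishes at both ends of $(0,s)$, and $|(h^\mu\zeta)'|\le2h^\mu$. Hence
$$\int_0^sh^\mu\zeta\,\frac{L'}L\,dh\le\int_0^sh^\mu\zeta\;d(\ln L)=-\int_0^s(h^\mu\zeta)'\ln L\,dh\le2V+C .$$
Therefore $\int h^\mu\ln_-(L|f'(a)|)\le2\eta V+C$, and the same holds for $b$. The bracket in \eqref{S} equals
$$\ln\big(L|f'(a)|\big)+\ln\big(L|f'(b)|\big)-2(1-\kappa)\ln L .$$
It follows that
$$S[f;x,s]\ge\int_0^sh^\mu\Big(\ln_+\big(L|f'(a)|\big)+\ln_+\big(L|f'(b)|\big)\Big)dh+(1-\kappa)V-C .$$
We conclude with $\ln_+|f'|\le\ln_+(L|f'|)+\ln_-L$.
\end{proof}

The next lemma is in the spirit of the real-variable proofs of the weighted inequality of \cite{CCF} given in \cite{K,LR}.

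\begin{lem}[\bf A Hardy-type inequality]\label{lha}
There is $c_1=c_1(\sigma,\mu)\in(0,1)$ such that, for every non-decreasing $A:(0,s)\to(0,\infty)$ with $\inf A>0$,
$$Z:=\iint_{0<h<k<s}(k^\mu-h^\mu)\frac{A(h)}{A(k)^{2+\sigma}}\,dh\,dk\ \ge\ c_1Y,\qquad\mbox{where }Y:=\int_0^s\frac{k^{1+\mu}}{A(k)^{1+\sigma}}\,dk .$$
\end{lem}

\begin{proof}
Let $c_2=\int_{1/2}^1(1-r^\mu)\,dr$ and $\lambda=16^{1/(1+\sigma)}$. Keeping only $h>k/2$ gives
$$Z\ge c_2\int_0^sk^{1+\mu}A(k/2)\,A(k)^{-2-\sigma}\,dk .$$
According to whether $A(k)\le\lambda A(k/2)$ or not, one of the two terms on the right below dominates the left side:
$$A(k)^{-1-\sigma}\le\lambda\,A(k/2)\,A(k)^{-2-\sigma}+\tfrac1{16}A(k/2)^{-1-\sigma}.$$
Multiply by $k^{1+\mu}$ and integrate. As $2^{2+\mu}\le8$, we obtain $Y\le\lambda Z/c_2+Y/2$. Since $Y$ is finite, $c_1=c_2/(2\lambda)$ works.
\end{proof}

We now fix
\begin{equation}\label{kappa}
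\kappa=1-\frac{(1+\sigma)c_1}{32},\qquad\nu=\frac{c_\sigma c_1}{48}.
\end{equation}

\begin{lem}[\bf Sign of the entropy production]\label{lpr}
Let $\delta>0$, $f\in\cC$ and $0<s<f(x)$, and assume $L\ge\delta/2$ on $(0,s)$. Then
\begin{equation}\label{prod}
R:=\int_0^sh^\mu\Big(\cL_\delta f(a)+\cL_\delta f(b)-\frac{2\kappa}L\int_a^b\cL_\delta f\Big)dh\le-\nu\sup_y\frac{(s-f(y))_+^{2+\mu}}{(|x-y|+\delta)^{1+\sigma}} .
\end{equation}
If $f\in C^{1,\beta}_b$ with $\beta>\max(\sigma,0)$, this also holds for $\delta=0$.
\end{lem}

\begin{proof}
We write $m=m_\delta$, $\cL=\cL_\delta$ and $K(r)=\int_r^\infty m=\frac{c_\sigma}{1+\sigma}(r+\delta)^{-1-\sigma}$.

\step{Step 1 (Reduction to the intervals $I(h)$)}
We have $f(a)=f(b)=s-h$, and $\cL$ is symmetric and vanishes on constants. So the bracket in \eqref{prod} equals $\int_\R(s-h-f(y))\,G_h(y)\,dy$, where
$$G_h(y)=m(y-a(h))+m(y-b(h))+\frac{2\kappa}{L(h)}\,\cL\one_{I(h)}(y).$$
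The norms $\|G_h\|_{L^1(\R)}$ are at most $6\|m\|_{L^1(\R)}$, which justifies the uses of Fubini's theorem below.

We claim that $G_h\ge0$. For $y\in I(h)$ all three terms are positive. For $y\notin I(h)$ we have $\cL\one_{I(h)}(y)=-\int_{I(h)}m(y-z)\,dz$, and $z\mapsto m(y-z)$ is convex on $I(h)$. Its mean is thus at most the average of its two endpoint values, which proves the claim.

We may therefore replace $f$ by the smaller function $\underline f=\int_0^s\one_{I(k)}\,dk$. Since
$$s-h-\underline f=\int_h^s\one_{\R\setminus I(k)}\,dk-\int_0^h\one_{I(k)}\,dk,$$
we obtain
\begin{equation}\label{pairs}
R\le\iint_{0<h<k<s}\big(h^\mu P^+-k^\mu P^-\big)\,dh\,dk,\qquad P^+=\int_{\R\setminus I(k)}G_h,\quad P^-=\int_{I(h)}G_k .
\end{equation}

\step{Step 2 (Two nested intervals)}
Fix $h<k$, and put $L=L(h)$, $p=a(h)-a(k)$ and $q=b(k)-b(h)$. Since $K$ decreases,
$$\Gamma:=\int_{I(h)}\int_{\R\setminus I(k)}m(y-z)\,dy\,dz=\int_p^{p+L}K+\int_q^{q+L}K\ \ge\ L\big(K(p+L)+K(q+L)\big).$$
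Integrating the three terms of $G_h$ and of $G_k$, we find
\begin{align*}
P^+&=K(p)+K(p+L)+K(q)+K(q+L)-\frac{2\kappa}L\,\Gamma,\\
P^-&=K(p)-K(p+L)+K(q)-K(q+L)+\frac{2\kappa}{L(k)}\,\Gamma .
\end{align*}
The singular terms $K(p)$ and $K(q)$ cancel in the difference, and
$$P^+-P^-\le2(1-\kappa)\big(K(p+L)+K(q+L)\big),\qquad P^-\ge\int_p^{p+L}m+\int_q^{q+L}m .$$
Writing $h^\mu P^+-k^\mu P^-=h^\mu(P^+-P^-)-(k^\mu-h^\mu)P^-$ in \eqref{pairs}, we get $R\le R_a+R_b$, where
$$R_a=\iint_{0<h<k<s}\Big(2(1-\kappa)\,h^\mu K(p+L)-(k^\mu-h^\mu)\int_p^{p+L}m\Big)dh\,dk$$
and $R_b$ is the same expression with $q$ in place of $p$.

\step{Step 3 (Absorption)}
Let $A(h)=x-a(h)+\delta$. Then
$$p+L+\delta\ge A(k),\qquad p+\delta\le A(k),\qquad L\ge A(h)/3,$$
where the last inequality uses $\delta\le2L$. Hence $K(p+L)\le\frac{c_\sigma}{1+\sigma}A(k)^{-1-\sigma}$, and
$$\int_p^{p+L}m\ge\int_p^{p+A(h)/3}m\ge\frac{A(h)}3\,c_\sigma\Big(\frac43A(k)\Big)^{-2-\sigma}\ge\frac{c_\sigma}8\,\frac{A(h)}{A(k)^{2+\sigma}} .$$
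By Lemma \ref{lha} and \eqref{kappa},
$$R_a\le c_\sigma\Big(\frac{2(1-\kappa)}{1+\sigma}\,Y-\frac Z8\Big)\le-\frac{c_\sigma c_1}{16}\,Y=-3\nu Y .$$
Now let $y<x$ with $d:=s-f(y)>0$. For $h<d$ we have $y\notin I(h)$, so $A(h)\le x-y+\delta$. This gives $3Y\ge d^{2+\mu}(x-y+\delta)^{-1-\sigma}$. The term $R_b$ and the points $y>x$ are treated symmetrically. In particular $R_a,R_b\le0$, and \eqref{prod} follows.

\step{Step 4 (The case $\delta=0$)}
Since $\inf L>0$, inequality \eqref{prod} holds for all small $\delta>0$. For $f\in C^{1,\beta}_b$, dominated convergence in $\cL_\delta f(x)=\int_0^\infty m_\delta(z)(2f(x)-f(x+z)-f(x-z))\,dz$ shows that $\cL_\delta f\to\cL_0f$ uniformly. We let $\delta\to0$ for each fixed $y$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{pent}]
Let $(a_0(h),b_0(h))$ be the intervals associated with $(\theta_0,\xi,s)$. By Proposition \ref{pap} ii), those associated with $(\td(t),X(t,\xi),s)$ have endpoints $a=X(t,a_0)$ and $b=X(t,b_0)$, for every $t\le T$. By \eqref{inv}, for a.e.\ $h$,
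$$\ln|\partial_x\td(t,a)|=\ln|\theta_0'(a_0)|-\ln\partial_\xi X(t,a_0),$$
and likewise for $b$. Moreover
$$\partial_t\ln\partial_\xi X(t,a_0)=-\cL_{\delta(t)}\td(t,a),\qquad\partial_tL=-\int_a^b\cL_{\delta(t)}\td .$$
Hence $t\mapsto S[\td(t);X(t,\xi),s]$ is finite and Lipschitz on $[0,T]$, with no jump at the times $t_i$, and it starts from $S[\theta_0;\xi,s]$. Its derivative is the quantity $R$ of Lemma \ref{lpr}. That lemma applies by Proposition \ref{pap} i), and we integrate in time.
\end{proof}

To state the consequences, we introduce
$$F(t,x)=\sup_{y\ne x}\frac{(\td(t,x)-\td(t,y))_+^{2+\mu}}{(|x-y|+\delta(t))^{1+\sigma}},\qquad Q(t)=\int_\Omega|\partial_x\td(t,x)|\,F(t,x)\,dx .$$

\begin{cor}[\bf $\delta$-uniform estimates]\label{cun}
The function $\td$ satisfies \eqref{ent}. For every $\xi$,
\begin{equation}\label{life}
\int_0^\infty\one_{\{g(t,\xi)=\theta_0(\xi)\}}\,F(t,X(t,\xi))\,dt\le C .
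\end{equation}
Moreover $\int_0^\infty Q\,dt\le C$, and for all $t\ge0$ and $z>0$,
\begin{equation}\label{incr}
\|\Delta_z\td(t)\|_\infty^{3+\mu}\le4(z+\delta(t))^{1+\sigma}Q(t),\qquad
\|\Delta_z\td(t)\|_{3+\mu}^{3+\mu}\le4z(z+\delta(t))^{1+\sigma}Q(t).
\end{equation}
\end{cor}

\begin{proof}
By Lemma \ref{lco}, each of the two terms on the left in Proposition \ref{pent} is at most $C$. The bound on the second term gives \eqref{life}, by monotone convergence as $s\uparrow\theta_0(\xi)$. (If $\theta_0(\xi)=0$ the integrand vanishes.) By Proposition \ref{pap} ii) and the change of variables $x=X(t,\xi)$,
$$Q(t)=\int_\Omega|\theta_0'(\xi)|\,\one_{\{g(t,\xi)=\theta_0(\xi)\}}\,F(t,X(t,\xi))\,d\xi .$$
Hence $\int_0^\infty Q\le C\|\theta_0'\|_1$.

Let $f=\td(t)$, and let $y$ be an endpoint of $[x,x+z]$ where $f$ takes the smaller of its two values. On this segment $F\ge(f-f(y))_+^{2+\mu}(z+\delta(t))^{-1-\sigma}$. Multiplying by $|f'|$ and integrating, we get
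$$|\Delta_zf(x)|^{3+\mu}\le4(z+\delta(t))^{1+\sigma}\int_x^{x+z}|f'|\,F .$$
This yields both inequalities in \eqref{incr}. For the first one on $\T$, it is enough to consider $z\le1$.

It remains to prove \eqref{ent}, and we may assume $f(x)>0$. By \eqref{coer} and monotone convergence as $s\uparrow f(x)$,
$$\int_0^{f(x)}h^\mu\ln_+|f'(b(h))|\,dh\le C,$$
where $b(h)$ now corresponds to the level $f(x)-h$. The function $D(y)=f(x)-\min_{[x,y]}f$ is non-decreasing and absolutely continuous on $[x,\infty)$. For a.e.\ $h\in(0,f(x))$, it takes the value $h$ there only at $b(h)$, and $D'(b(h))=1/b'(h)=|f'(b(h))|$. By the area formula, the last integral equals $\int_x^\infty D^\mu D'\ln_+D'\,dy$. Since $v'_{f,x}=(1+\mu)D^\mu D'$ and $D\le M$, this gives the bound on $(x,\infty)$. The other half-line is symmetric.
\end{proof}

\begin{lem}[\bf Estimate of the nonlinear term]\label{lnl}
For $f\in\cC$ and $\varphi\in C^1_c(\Omega)$,
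\begin{equation}\label{nzb}
|n_z(f,\varphi)|\le C\|\varphi\|_{W^{1,\infty}}\min\big(1,\ z^2+\|\Delta_zf\|_2^2\big).
\end{equation}
There is $\varepsilon=\varepsilon(\sigma)>0$ such that, with $Q_0$ denoting $Q$ for $\mu=\mu_0:=\min(1,1-\sigma)$,
\begin{equation}\label{gain}
m_{\delta(t)}(z)\big(z^2+\|\Delta_z\td(t)\|_2^2\big)\le C\,z^{\varepsilon-1}\big(1+Q_0(t)^{1/2}\big)\qquad\mbox{for }0<z\le1 .
\end{equation}
In particular $|\cN_{\delta(t)}(\td(t),\varphi)|\le C\|\varphi\|_{W^{1,\infty}}(1+Q_0(t)^{1/2})$.
\end{lem}

\begin{proof}
Estimate \eqref{nzb} follows from the second expression in \eqref{nz}, from \eqref{W}, and from
$$\|\Delta_zf\|_1\le z\|f'\|_1,\qquad|\Delta_z(\varphi f)|\le\|\varphi\|_\infty|\Delta_zf|+Mz\|\varphi'\|_\infty .$$
Let $\rho=1/(2+\mu_0)\le1/2$ and $\varepsilon=(1+\sigma)\rho-\sigma$. Then $\varepsilon=(1-\sigma)^2/(3-\sigma)$ if $\sigma\ge0$, and $\varepsilon=(1-2\sigma)/3$ if $\sigma<0$. In both cases $0<\varepsilon\le\mu_0$. By H\"older's inequality and \eqref{incr},
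$$\|\Delta_z\td\|_2^2\le\|\Delta_z\td\|_1^{1-\rho}\Big(\|\Delta_z\td\|_{3+\mu_0}^{3+\mu_0}\Big)^\rho\le C\,z\,(z+\delta(t))^{\sigma+\varepsilon}\,Q_0^\rho .$$
Multiplying by $m_{\delta(t)}(z)$, and using $z^{-\sigma}\le z^{\varepsilon-1}$, we get \eqref{gain}.
\end{proof}

\section{Passage to the limit and proof of the theorems}\label{s4}

\subsection{Preliminary results}

\begin{lem}[\bf Continuity]\label{lcon}
For all $t,t'\ge0$ and all $x,x'$,
$$|\td(t,x)-\td(t',x')|\le C\,\omega_\mu\big(|t-t'|+|x-x'|+\delta\big).$$
\end{lem}

\begin{proof}
As $0\le\td\le M$, we may assume that the argument of $\omega_\mu$ is at most $1$. Let $f=\td(t)$, $|x-y|\le r\le1$ and $f(y)<f(x)$. We split the integral below according to whether $|v'_{f,x}|\le r^{-1/2}$ or not, and we use \eqref{ent}:
$$(f(x)-f(y))^{1+\mu}\le\int_{[x,y]}|v'_{f,x}|\le r^{1/2}+\frac C{\ln(e+r^{-1/2})} .$$
So $C\omega_\mu$ is a modulus of continuity of $\td(t)$.

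Next we apply Proposition \ref{pap} iii) with a mollifier $\varphi$ centred at $x$, of radius $r\le1/2$, so that $\|\varphi\|_{W^{1,\infty}}\le Cr^{-2}$. By Lemma \ref{lnl} and the bound $\int Q_0\le C$,
$$|\td(t,x)-\td(t',x)|\le C\omega_\mu(r)+Cr^{-2}\big(|t-t'|^{1/2}+\delta\big).$$
The choice $r=\frac12(|t-t'|+\delta)^{1/8}$ finishes the proof.
\end{proof}

We shall use the Banach--Zarecki theorem \cite[Chapter IX]{N}: a continuous function of bounded variation that maps null sets to null sets is absolutely continuous.

\begin{lem}[\bf Absolute continuity]\label{lac}
Let $f$ be continuous and locally of bounded variation on $\R$. If $v_{f,x}$ is locally absolutely continuous for every $x$, then so is $f$.
\end{lem}

\begin{proof}
Let $E$ be a null set, and $D_x=v_{f,x}^{1/(1+\mu)}$. Each set $D_x(E)$ is null. For a.e.\ $\lambda$, the set $f^{-1}(\lambda)$ is locally finite and contains no strict local maximum, since strict local maxima are countable. Suppose that such a $\lambda$ equals $f(y)$ with $y\in E$. Then $f>\lambda$ in a one-sided neighbourhood of $y$. For a rational $x$ in this neighbourhood we have $\lambda=f(x)-D_x(y)$. Hence $f(E)$ is contained in a countable union of null sets.
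\end{proof}

\subsection{Proof of Theorems \ref{th1} and \ref{th2}}

\begin{proof}[\bf Proof of Theorem \ref{th1}]
Take $\delta_j\to0$ and any admissible starting times $t_{0,j}$. Let $\theta^j$ be the corresponding approximate solutions. They do not depend on $\mu$.

\step{Step 1 (Compactness)}
We extract a subsequence that converges on a countable dense set. By Lemma \ref{lcon}, it converges locally uniformly on $[0,\infty)\times\Omega$ to a function $\theta$ that satisfies \eqref{mod} for every $\mu$. Proposition \ref{pap} iii) gives $\theta(0)=\theta_0$.

\step{Step 2 ({\it A priori} bounds)}
The bounds on $\theta^j(t)$ in $L^1$, in $L^\infty$ and in total variation pass to the limit. For fixed $(t,x)$, the functions $v_{\theta^j(t),x}$ converge locally uniformly to $v_{\theta(t),x}$. Their derivatives are equi-integrable by \eqref{ent}, so they converge weakly in $L^1_{loc}$ by the Dunford--Pettis theorem. Thus $v_{\theta(t),x}$ is absolutely continuous, and it satisfies \eqref{ent} by convexity. Lemma \ref{lac} now shows that $\theta(t)\in\cC$.

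Let $Q^j$ be the function $Q$ associated with $\theta^j$. By \eqref{incr} we have $[\theta(t)]_\alpha^{3+\mu}\le4\liminf_jQ^j(t)$. Fatou's lemma gives \eqref{hol}.

\step{Step 3 (The equation)}
Fix $T>0$ and a test function $\varphi$. By \eqref{gain}, for $0<r\le1$,
\begin{equation}\label{small}
\int_0^T\!\!\int_0^rm_{\delta_j(t)}(z)\big(z^2+\|\Delta_z\theta^j(t)\|_2^2\big)\,dz\,dt\le C(1+T)\,r^\varepsilon .
\end{equation}
By Fatou's lemma the same bound holds for $m_0$ and $\theta$. Since $\|\Lambda^{(1+\sigma)/2}f\|_2^2=\int_0^\infty m_0(z)\|\Delta_zf\|_2^2\,dz$, we get $\theta\in L^2(0,T;\dot H^{(1+\sigma)/2})$.

For fixed $(t,z)$, the second expression in \eqref{nz} involves no derivative of $f$, and only its values on a compact set. Hence $n_z(\theta^j(t),\varphi(t))\to n_z(\theta(t),\varphi(t))$. By \eqref{nzb}, dominated convergence applies on $\{z\ge r\}$, while \eqref{small} makes the contribution of $\{z<r\}$ uniformly small. Passing to the limit in Proposition \ref{pap} iii), we obtain
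\begin{equation}\label{lim}
\int_\Omega\theta(T)\varphi(T)-\int_\Omega\theta_0\varphi(0)=\int_0^T\Big(\int_\Omega\theta\,\partial_t\varphi+\cN_0(\theta,\varphi)\Big)dt .
\end{equation}
For large $T$ this is \eqref{weak}.

\step{Step 4 (Mass balance)}
On $\T$, taking $\varphi=1$ on $[0,T]$ in \eqref{lim} gives \eqref{mass}. On $\R$ we take $\varphi=\chi(x/\lambda)$, with $\chi$ a cut-off equal to $1$ near $0$, and let $\lambda\to\infty$. Then $n_z(\theta,\varphi)\to-\|\Delta_z\theta\|_2^2$, and \eqref{nzb} provides the domination. This proves \eqref{mass}, and with it $\theta\in L^2(0,\infty;\dot H^{(1+\sigma)/2})$.

\step{Step 5 (The case $\sigma<1/2$)}
Choose $\mu$ so small that $\alpha=(1+\sigma)/(3+\mu)>\sigma$. Since $|W_z\theta|\le2z^{1+\alpha}[\theta]_\alpha$, the integral defining $u(t)$ converges uniformly for a.e.\ $t$. So $u(t)$ is continuous, and $\|u(t)\|_\infty\le C(1+[\theta(t)]_\alpha)$. The first expression in \eqref{nz} and Fubini's theorem give $\cN_0(\theta,\varphi)=-\int\varphi\,u\,\partial_x\theta$. Hence $\partial_t\theta=-u\,\partial_x\theta$, and this function lies in $L^3_{loc}([0,\infty);L^1)$ by \eqref{hol}.
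\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th2}]
For $t<t_0<T^*$, the function $\td$ is the classical solution, $\delta(t)=0$ and $g(t,\cdot)=\theta_0$. So \eqref{life} gives \eqref{traj} on $[0,t_0)$, and we let $t_0\uparrow T^*$. For ii), we choose $t_{0,j}\uparrow T^*$ in the previous proof. The limit then coincides with the classical solution on $[0,T^*)$.
\end{proof}

\end{document}
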